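\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\hM}{\widehat M}
\newcommand{\hf}{\widehat f}
\newcommand{\hh}{\widehat h}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\vel}{{\mathbf e}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Exponential mixing for dispersing billiard flows with cusps, \\
and sharp rates for related planar billiards}
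\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\'alint and Melbourne showed that the flow in a dispersing billiard with cusps mixes faster than any polynomial, for observables that are smooth along trajectories. We prove that it mixes {\em exponentially}, to all orders, and for all H\"older observables, including position and velocity. As a consequence, the time-one map satisfies the vector-valued almost sure invariance principle.

The same results hold for Bunimovich flowers. For stadia we obtain upper and lower bounds of order $1/t$ for H\"older observables. For the planar Lorentz gas with infinite horizon we prove that the velocity autocorrelation is asymptotic to an explicit multiple of $1/t$.
\end{abstract}

\section{Introduction}
\label{sec-intro}

Since the work of Young~\cite{Young98} and Chernov~\cite{Chernov99}, Young towers have been the standard route to decay of correlations for planar billiard maps. Less is known about a billiard flow $\phi_t$, with invariant volume $m$ and correlation function
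\[
\textstyle \rho_{v,w}(t)=\int v\,w\circ\phi_t\,dm-\int v\,dm\int w\,dm .
\]
For the periodic Lorentz gas with finite horizon and smooth scatterers, Chernov~\cite{Chernov07} proved a stretched exponential bound. Baladi, Demers \& Liverani~\cite{BDL} then proved exponential decay, using anisotropic Banach spaces; see~\cite{DL} for a recent survey. For other tables, the available method is the tower method of Melbourne~\cite{M07,M18,BM,BBM}. It gives at best superpolynomial rates, and it requires observables that are smooth in the flow direction. This excludes position and velocity.

In this paper we remove both limitations. The towers that we use are those already in the literature.

\begin{example}[Dispersing billiards with cusps]
\label{ex-cusps}
Here the table is bounded by dispersing arcs that meet at zero angle. Correlations for the billiard map decay at the slow rate $O(1/n)$~\cite{CM07,CZ08}. A long series of collisions in a cusp takes little time, and it has been expected that the flow mixes much faster, perhaps exponentially; see~\cite[Section~5.6]{CY} and~\cite{BM}. B\'alint \& Melbourne~\cite{BM} proved superpolynomial decay for observables that are smooth in the flow direction. To our knowledge this has remained the best result.

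Here {\em we prove exponential mixing of all orders for all H\"older observables}. We deduce the {\em vector-valued almost sure invariance principle (ASIP) for the time-one map}, which was left open in~\cite{BM}.
\end{example}

\begin{example}[Bunimovich flowers]
These tables are bounded by dispersing arcs and by focusing circular arcs. The known decay rates are polynomial for the map~\cite{CZ05} and superpolynomial for the flow~\cite{BM}. {\em We prove the same results as in Example~\ref{ex-cusps}.}
\end{example}

\begin{example}[Bunimovich stadia]
For the stadium flow, the bound $O(1/t)$ is known for observables that are smooth in the flow direction~\cite{BM,BBM}. {\em We prove it for all H\"older observables, with a matching lower bound at all large times} for mean zero observables that are positive on the bouncing ball orbits. We do not determine the exact asymptotics in this example.
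\end{example}

\begin{example}[Lorentz gases with infinite horizon]
Friedman \& Martin~\cite{FM} predicted that the velocity autocorrelation decays like $1/t$. Dettmann~\cite{Dettmann} conjectured more precisely that, for mean zero H\"older observables, only trajectories without collisions contribute at leading order (see~\cite[Conjecture~3]{NSV}). B\'alint, Butterley \& Melbourne~\cite{BBM} proved the bound $O(1/t)$ for observables that are smooth in the flow direction. {\em We prove both conjectures for planar tables with smooth disjoint scatterers.}
\end{example}

\begin{rmk}
As in Dolgopyat~\cite{Dolgopyat}, the main task is to bound twisted transfer operators at a high frequency $b$. The usual obstacle is that the stable foliation of a billiard is only measurable. We avoid it by cutting an orbit into a past and a future, and proving one bilinear estimate (Proposition~\ref{prop-bilinear}) that gains a power of $|b|$ and uses no regularity of holonomies.

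Several ingredients come from earlier work. The interpretation of temporal distance as symplectic area is classical~\cite{KB,CM}, and underlies Liverani's theorem on contact Anosov flows~\cite{Liverani} as well as~\cite{Chernov07,BDL}. Localisation slightly above the scale $|b|^{-1/2}$ is used for smooth contact flows by Tsujii~\cite{Tsujii}. The link between Dolgopyat's method and bilinear oscillatory estimates appears in Dyatlov \& Jin~\cite{DJ}. Lemma~\ref{lem-regen} adapts the coupling of Korepanov, Kosloff \& Melbourne~\cite{KKM}. At low frequencies we use a Laplace transform formula in the style of Pollicott~\cite{Pollicott}, and a Wiener lemma as in operator renewal theory~\cite{G04,MT}.
\end{rmk}

Section~\ref{sec-Young} lists the properties of Young towers that we need and states two general theorems. These are proved in Sections~\ref{sec-temporal}--\ref{sec-proofs} and applied to the four examples in Section~\ref{sec-bill}.

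\section{Young towers and flows}
\label{sec-Young}

Let $Q$ be a compact domain in $\R^2$ or $\T^2$ with piecewise $C^3$ boundary. The billiard flow $\phi_t$ acts on pairs $(q,\vel)\in Q\times S^1$ and preserves normalised volume $m$. The collision space $M$ has the usual coordinates $(r,\varphi)$. We write $f:M\to M$ for the billiard map, $h$ for the free flight time, and $d\mu=\cos\varphi\,dr\,d\varphi$. Let $\hM\subset M$ be a set visited by almost every orbit, with first return map $\hf$ and corresponding flight time $\hh$. Throughout, $C$ and $c$ are positive constants whose values may change.

\subsubsection*{Observables}

Extend $v:Q\times S^1\to\mathbb C$ by zero to the group $\R^2\times S^1$ (or $\T^2\times S^1$). For $\eta\in(0,1]$, let $\cH^\eta$ be the space of $v$ for which
\[
\|v\|_\eta=|v|_\infty+\sup_{0<|z|\le1}|z|^{-\eta}\int|v(\cdot+z)-v|\,d{\rm Leb}<\infty .
\]
This space contains all $\eta$-H\"older functions on $Q\times S^1$, with no matching condition at collisions. It also contains indicators of sets with piecewise smooth boundary.

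\subsubsection*{Standing assumptions}

We say that an iterate of $\hf$ is smooth on an arc if it agrees there with a fixed iterate of $f$, and none of the collisions involved is grazing or at a corner. We assume the following for some $\theta\in(0,1)$.

\begin{itemize}
\item[(Y1)] There are two families of arcs, the stable and the unstable {\em leaves}, with uniformly bounded length and curvature. Leaves in the same family are disjoint. Two leaves from each family bound a closed topological rectangle $U$ in the interior of $M$, and every leaf joins two opposite sides within $U$. Each stable leaf meets each unstable leaf exactly once, at an angle bounded below. The set $Y\subset\hM$ of intersection points is compact.

\item[(Y2)] For $n\ge0$, the map $\hf^n$ is smooth on each stable leaf and $\hf^{-n}$ is smooth on each unstable leaf. The images have length at most $C\theta^n$.

\item[(Y3)] There are disjoint compact sets $Y_a\subset Y$ and integers $R_a\ge1$, indexed by a countable set $\mathcal A$. Put $F=\hf^{R_a}$ on $Y_a$. Then $Y_a$ is the trace on $Y$ of a union of stable leaves, and $FY_a$ is the trace on $Y$ of a union of unstable leaves. For $y\in Y_a$, the leaves through $y$ and $Fy$ satisfy $\hf^{R_a}\gamma^s(y)\subset\gamma^s(Fy)$ and $\hf^{-R_a}\gamma^u(Fy)\subset\gamma^u(y)$.
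\end{itemize}

Let $\sigma$ be the shift on $\Sigma=\mathcal A^\Z=\Sigma^-\times\Sigma^+$. We write $x=(\omega,\xi)$, with past $\omega=(x_j)_{j<0}$ and future $\xi=(x_j)_{j\ge0}$. Conditions (Y1)--(Y3) give the usual coding $\pi:\Sigma\to Y$, with $\pi x\in Y_{x_0}$ and $\pi\sigma=F\pi$. It need not be injective. The unstable leaf through $\pi x$ depends only on $\omega$, and the stable leaf only on $\xi$. We denote them by $\gamma^u(\omega)$ and $\gamma^s(\xi)$. Put
\[
R(x)=R_{x_0},\qquad H(x)=\sum_{0\le i<R(x)}\hh(\hf^i\pi x).
\]
Give $\Sigma^+$ the metric $\theta^{\min\{j:\,\xi_j\ne\xi'_j\}}$. Let $|g|_\theta$ denote the Lipschitz constant of $g$, and let $\cB$ be the Banach space with norm $\|g\|=|g|_\infty+|g|_\theta$.

\begin{itemize}
\item[(Y4)] There is a $\sigma$-invariant probability measure $\nu$, with marginals $\nu^\pm$ on $\Sigma^\pm$, such that the transfer operator of $(\sigma,\nu^+)$ has the form
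\[
Lg(\xi)=\sum_{a}p_a(\xi)g(a\xi),\qquad \sup_a|\log p_a|_\theta<\infty .
\]
Moreover $\nu(R>n)=O(e^{-cn})$, and $\sum_{i\ge0}(\hf^i\pi)_*(\nu|_{\{R>i\}})$ is a constant multiple of $\mu|_{\hM}$.
\end{itemize}

These conditions say that $\hf$ is modelled by a Young tower with exponential tails~\cite{Young98}, whose SRB measure is the Liouville measure and whose leaves have bounded curvature. Our last assumption is elementary to check (Lemma~\ref{lem-J}).

\begin{itemize}
\item[(J)] Let $\dot y$ be a tangent vector at a point $y$ where $\hf$ is smooth. Let $J(u)$ be its Jacobi field, that is, the component of the variation of $q(\phi_uy)$ normal to the trajectory. Then
$|J(u)|\le C(1+\hh(y))(|\dot y|+|D\hf\dot y|)$ for $0\le u\le\hh(y)$.
\end{itemize}

\subsubsection*{Decay of correlations}

\begin{thm}
\label{thm-exp}
Assume {\rm(Y1)--(Y4)} and {\rm(J)}, and suppose that $\hh$ is bounded. For each $\eta\in(0,1]$ there exist $C,c>0$ such that
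\[
|\rho_{v,w}(t)|\le C\|v\|_\eta\|w\|_\eta\,e^{-ct}
\quad\text{for all $v,w\in\cH^\eta$ and $t\ge0$.}
\]
More generally, let $v_1,\dots,v_N\in\cH^\eta$ with $|v_i|_\infty=1$, let $t_1\le\dots\le t_N$, and let $1\le i_0<N$. Then, with $C,c$ independent of $N$,
\begin{multline}
\label{eq-multi}
\Big|\int\prod_{i}v_i\circ\phi_{t_i}\,dm-\int\prod_{i\le i_0}v_i\circ\phi_{t_i}\,dm\int\prod_{i>i_0}v_i\circ\phi_{t_i}\,dm\Big|\\
\le Ce^{-c(t_{i_0+1}-t_{i_0})}\sum_i\|v_i\|_\eta .
\end{multline}
\end{thm}

Let $N_t$ be the number of visits to $\hM$ during the time interval $(0,t]$.

\begin{thm}
\label{thm-poly}
Assume {\rm(Y1)--(Y4)} and {\rm(J)}, and suppose that $\nu(H>t)=O(t^{-\beta-1})$ for some $\beta>0$. There is a constant $K_0$ such that the sets $E_t=\{N_t\le K_0\log t\}$ satisfy $m(E_t)=O(t^{-\beta})$ and
\[
\rho_{v,w}(t)=\int_{E_t}v\,w\circ\phi_t\,dm+O\big(\|v\|_\eta\|w\|_\eta\,t^{-\beta'}\big)
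\]
for every $\beta'<\min\{2\beta,\beta+1\}$ and all mean zero $v,w\in\cH^\eta$. In particular, $|\rho_{v,w}(t)|\le C\|v\|_\eta\|w\|_\eta\,t^{-\beta}$ for all $v,w\in\cH^\eta$.
\end{thm}

\begin{rmk}
No superexponential rate is possible in Theorem~\ref{thm-exp}. A constant sequence in $\Sigma$ gives a nonsingular periodic orbit. Let $w$ be the indicator of a small fixed tube around it, and let $v$ be the indicator of a ball of radius $e^{-Ct}$ centred on it, with $C$ large. The norms are bounded independently of $t$, and $\rho_{v,w}(t)\ge ce^{-3Ct}$.
\end{rmk}

\subsubsection*{Statistical limit laws}

\begin{cor}
\label{cor-ASIP}
In the setting of Theorem~\ref{thm-exp}, let $v:Q\times S^1\to\R^d$ have mean zero and components in $\cH^\eta$, and let $\eps>0$. After enlarging the probability space, there is a $d$-dimensional Brownian motion $\mathcal W$, possibly degenerate, such that
\[
\textstyle\sum_{0\le l<n}v\circ\phi_l=\mathcal W(n)+o(n^{1/4+\eps})\quad\text{almost surely.}
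\]
\end{cor}

\begin{proof}
By Gou\"ezel~\cite[Theorem~1.2]{G10}, this conclusion holds for any bounded centred stationary process $(X_l)$ with the following property. For all integers $b_1<\dots<b_{n+n'+1}$ and $k\ge1$, and all $z_j\in\R^d$ with $|z_j|\le1$, the covariance of
\[
\exp\Big(i\sum_{j\le n}\,\sum_{b_j\le l<b_{j+1}}z_j\cdot X_l\Big)
\quad\text{and}\quad
\exp\Big(i\sum_{n<j\le n+n'}\,\sum_{b_j\le l<b_{j+1}}z_j\cdot X_{l+k}\Big)
\]
has modulus at most $C(1+\max_j(b_{j+1}-b_j))^{C(n+n')}e^{-ck}$. The functions $e^{iz\cdot v}$, $|z|\le1$, are bounded in $\cH^\eta$. So for $X_l=v\circ\phi_l$, estimate~\eqref{eq-multi} gives the stronger bound $C(b_{n+n'+1}-b_1)e^{-ck}$.
\end{proof}

\section{The temporal distance function}
\label{sec-temporal}

In Sections~\ref{sec-temporal}--\ref{sec-proofs} we assume the hypotheses of Theorem~\ref{thm-poly}. If $\hh$ is bounded, then $H$ has exponential tails, so this includes the setting of Theorem~\ref{thm-exp}.

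We first record standard consequences of (Y4). For words $\ba$ of length $n$, define the weights $p_\ba$ by $L^ng(\xi)=\sum_\ba p_\ba(\xi)g(\ba\xi)$. Then $\int p_\ba\,d\nu^+=\nu[\ba]$, and $|\log p_\ba|_\theta\le C_0$ uniformly in $\ba$. Taking the limit of $p_\ba(\xi)/\nu[\ba]$ along $\ba=\omega_{-n}\cdots\omega_{-1}$ gives
\begin{equation}
\label{eq-product}
d\nu=\Lambda\,d\nu^-d\nu^+,\qquad C^{-1}\le\Lambda\le C,\qquad \sup_\omega\|\Lambda(\omega,\cdot)\|\le C .
\end{equation}
By the last part of (Y4), the map $(x,u)\mapsto\phi_u\pi x$ is a measure-preserving semiconjugacy from the suspension with roof $H$ to the billiard flow. Also $\pi_*\nu\le C\mu$, and so
\begin{equation}
\label{eq-density}
\pi_*(\nu^-\times\nu^+)\le C\,{\rm Leb}.
\end{equation}

\subsection{Regularity of the roof function}

Let $\alpha=\langle\vel,dq\rangle=\sin\varphi\,dr$. Differentiating the length of a free flight gives $dh=f^*\alpha-\alpha$. If $x,y\in\Sigma$ have the same future or the same past, write $\int_x^y\alpha$ for the integral along the arc $\gamma$ of the common leaf from $\pi x$ to $\pi y$. Suppose that $x_j=y_j$ for all $j\ge0$, or for all $j\le0$. By (Y2) and (Y3), $\hf^{R(x)}$ is smooth on $\gamma$ and maps it to the corresponding arc from $\pi\sigma x$ to $\pi\sigma y$. Hence
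\begin{equation}
\label{eq-exact}
H(y)-H(x)=\int_{\sigma x}^{\sigma y}\alpha-\int_x^y\alpha .
\end{equation}

\begin{lemma}
\label{lem-reg}
Let $q_u(x)$ be the position of $\phi_{\min\{u,H(x)\}}\pi x$. If $k\ge0$ and $x_j=y_j$ for $|j|\le k$, then
\[
|H(x)-H(y)|\le C\theta^k,\qquad \sup_{u\ge0}|q_u(x)-q_u(y)|\le C(1+H(x))\theta^k .
\]
\end{lemma}

\begin{proof}
Passing through the sequence with the past of $x$ and the future of $y$, we reduce to the two cases in~\eqref{eq-exact}. Write $R=R(x)$. In the first case, $\gamma$ is the image of a stable arc under at least $k$ iterates of $\hf$. In the second, $\hf^R\gamma$ is the image of an unstable arc under at least $k$ iterates of $\hf^{-1}$. In both cases (Y2) gives
\[
\textstyle\sum_{i=0}^{R}|\hf^i\gamma|\le C\theta^k .
\]
Since $dh=f^*\alpha-\alpha$, the flight time for $\hf^R$ varies by at most $C\theta^k$ along $\gamma$. This proves the first estimate.

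The stopped position $q_u$ is defined at every point of $\gamma$ and is locally Lipschitz there. Consider its derivative along a tangent vector $\dot y$ to $\gamma$. Before the stopping time, the component along the velocity is conserved and equals $\alpha(\dot y)$, and the normal component is the Jacobi field. After the stopping time, the derivative is at most $|D\hf^R\dot y|$. By (J), the derivative is therefore bounded by $C(1+H(x))\sum_{i=0}^R|D\hf^i\dot y|$. Now integrate over $\gamma$.
\end{proof}

We make the usual reduction to a one-sided roof function. Fix $(\omega^*,\xi^*)\in\Sigma$, and for $x=(\omega,\xi)$ put
\[
\chi(x)=\sum_{n\ge0}\big(H\sigma^n(\omega^*,\xi)-H\sigma^n(\omega,\xi)\big),
\qquad \psi=H+\chi-\chi\circ\sigma .
\]
Then $\chi$ is bounded and $\psi$ depends only on $\xi$. We replace $\theta$ by $\theta^{1/2}$ from now on. Then $|\chi(x)-\chi(y)|\le C\theta^k$ whenever $x_j=y_j$ for $|j|\le k$. Consequently the Birkhoff sums $\psi_n$ satisfy
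\begin{equation}
\label{eq-psi}
|\psi_n-H_n|\le C,\qquad |\psi_n(\ba\,\cdot)|_\theta\le C
\quad\text{for all words $\ba$ of length $n$.}
\end{equation}
Define
\[
\Delta(\omega,\xi)=\sum_{n\ge1}\big(\psi\sigma^{-n}(\omega,\xi)-\psi\sigma^{-n}(\omega,\xi^*)\big).
\]
If $\omega$ ends with the word $\ba$ of length $n$, then
\begin{equation}
\label{eq-Delta}
\psi_n(\ba\xi)=\psi_n(\ba\xi^*)+\Delta(\omega,\xi)+O(\theta^n).
\end{equation}
The mixed difference of $\Delta$ is the temporal distance function.

\begin{lemma}
\label{lem-area}
We have
$\Delta(\omega,\xi)-\Delta(\omega',\xi)+\Delta(\omega',\xi')-\Delta(\omega,\xi')=\oint\alpha$,
where the loop follows leaves through the images under $\pi$ of these four points, in this order.
\end{lemma}

\begin{proof}
Let $\mathcal Dg$ denote the same alternating sum for a function $g$ on $\Sigma$. Since $\mathcal D(\psi\sigma^n)=0$ for $n\ge0$, we have $\mathcal D\Delta=\sum_{n\in\Z}\mathcal D(\psi\sigma^n)$. Since $\mathcal D(\chi\sigma^n)\to0$ as $n\to\pm\infty$, this equals $\sum_{n\in\Z}\mathcal D(H\sigma^n)$. By~\eqref{eq-exact} and (Y2), the terms with $n\ge0$ telescope to the integral over the two stable sides. The terms with $n<0$ telescope to the integral over the two unstable sides.
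\end{proof}

\subsection{The bilinear estimate}

\begin{prop}
\label{prop-bilinear}
For all real $b$ with $|b|\ge1$ and all measurable $g^\pm:\Sigma^\pm\to\mathbb C$ with $|g^\pm|\le1$,
\[
\Big|\iint e^{-ib\Delta(\omega,\xi)}g^-(\omega)g^+(\xi)\,d\nu^-d\nu^+\Big|\le C|b|^{-1/24}.
\]
\end{prop}

\begin{proof}
We may suppose that $|b|$ is large. Put
\[
N=\lceil|b|^{11/24}\rceil,\qquad \ell=|b|^{-5/12},\qquad \eps=\ell^{3/2}.
\]

{\em Step 1: decomposition into cells.}
By (Y1), the leaves in each family are linearly ordered, and every leaf of the other family meets them in this order. By~\eqref{eq-density}, each single leaf has probability zero. So we can partition $\Sigma^-$ into sets $S_1^-,\dots,S_N^-$ of measure $1/N$ that correspond to consecutive intervals of unstable leaves. Partition $\Sigma^+$ into $S_1^+,\dots,S_N^+$ in the same way.

Call $x\in\Sigma$ {\em interior} if ${\rm dist}(\pi x,\partial U)\ge\ell^{1/2}$. By~\eqref{eq-density}, this fails with probability $O(\ell^{1/2})$. Given a base point $(\omega_0,\xi_0)$ in the cell $S_i^-\times S_j^+$, define sets $T^\pm=T^\pm_{ij}$ as follows. If the base point is not interior, both are empty. Otherwise, $T^-$ consists of those $\omega\in S_i^-$ such that $(\omega,\xi_0)$ is interior and the stable arc from $\pi(\omega_0,\xi_0)$ to $\pi(\omega,\xi_0)$ has length at most $\ell$. The set $T^+\subset S_j^+$ is defined symmetrically.

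Choose each base point at random, according to $\nu^-\times\nu^+$ conditioned on its cell. Let $(\omega,\xi)$ be an independent point with law $\nu^-\times\nu^+$, and let $(\omega_0,\xi_0)$ be the base point of its cell. Each of $(\omega_0,\xi_0)$, $(\omega,\xi_0)$ and $(\omega_0,\xi)$ has law $\nu^-\times\nu^+$. For fixed $\xi_0$, the sets $\pi(S_i^-\times\{\xi_0\})$ span nonoverlapping arcs of $\gamma^s(\xi_0)$, so at most $C/\ell$ of these arcs are longer than $\ell$. The index $i$ with $\omega\in S_i^-$ is uniformly distributed and independent of $\xi_0$. The same reasoning applies with past and future exchanged. Hence $(\omega,\xi)\notin\bigcup T^-_{ij}\times T^+_{ij}$ with probability at most
\begin{equation}
\label{eq-bad}
C\ell^{1/2}+C(N\ell)^{-1}.
\end{equation}
Fix base points for which the complement of $\bigcup T^-_{ij}\times T^+_{ij}$ has measure at most~\eqref{eq-bad}.

{\em Step 2: the phase on one cell.}
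Fix a cell with interior base point. Let $y_0=\pi(\omega_0,\xi_0)$, and let $\bt_s,\bt_u$ be unit tangent vectors to the two leaves at $y_0$. For $\omega\in T^-$, let $X(\omega)\in[-\ell,\ell]$ be the signed arclength from $y_0$ to $\pi(\omega,\xi_0)$. For $\xi\in T^+$, let $Z(\xi)\in[-\ell,\ell]$ be the signed arclength from $y_0$ to $\pi(\omega_0,\xi)$.

Let $\vartheta$ be the angle between $\bt_u$ and the tangent line to $\gamma^u(\omega)$ at $\pi(\omega,\xi_0)$. We claim that $\vartheta=O(\ell^{1/2})$. The leaves $\gamma^u(\omega_0)$ and $\gamma^u(\omega)$ continue for a length $\ell^{1/2}$ on both sides of $y_0$ and $\pi(\omega,\xi_0)$ respectively. At arclength $a$ from these points, with $|a|\le\ell^{1/2}$, their heights above the line $y_0+\R\bt_u$ are $O(\ell)$ and $a\sin\vartheta+O(\ell)$, by the curvature bound. If $\vartheta$ exceeded a large multiple of $\ell^{1/2}$, the two leaves would cross. This proves the claim, and the same holds for stable leaves.

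It follows that $\gamma^u(\omega)$ and $\gamma^s(\xi)$ contain arcs, parametrised by arclength $|a|\le2\ell$, of the form
\[
a\mapsto y_0+X\bt_s+a\bt_u+O(\eps),\qquad a\mapsto y_0+a\bt_s+Z\bt_u+O(\eps).
\]
The angle between $\bt_s$ and $\bt_u$ is bounded below, so these arcs cross. By uniqueness of the intersection point,
\begin{equation}
\label{eq-affine}
\pi(\omega,\xi)=y_0+X(\omega)\bt_s+Z(\xi)\bt_u+O(\eps).
\end{equation}
Thus the loop in Lemma~\ref{lem-area}, with $(\omega',\xi')=(\omega_0,\xi_0)$, has length $O(\ell)$. Side by side, it is $O(\eps)$-close to the boundary of the parallelogram at $y_0$ spanned by $X\bt_s$ and $Z\bt_u$. The straight line homotopy between the two loops has area $O(\ell\eps)$, and $d\alpha$ varies by $O(\ell)$ on the parallelogram. By Stokes' theorem, on $T^-\times T^+$ we have
\begin{equation}
\label{eq-phase}
\Delta(\omega,\xi)=\Delta(\omega,\xi_0)+\Delta(\omega_0,\xi)-\Delta(\omega_0,\xi_0)+\kappa X(\omega)Z(\xi)+O(\ell\eps).
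\end{equation}
Here $\kappa=\pm d\alpha_{y_0}(\bt_s,\bt_u)$ depends only on the cell. Also $|\kappa|\ge c$, since $\cos\varphi$ is bounded below on $U$.

{\em Step 3: Plancherel's theorem.}
Absorb the first three terms of~\eqref{eq-phase} into $g^\pm$, and define
\[
k^-(a)=\eps^{-1}\int_{T^-}1_{\{|X-a|\le\eps/2\}}\,g^-d\nu^-,\qquad
k^+(a)=\eps^{-1}\int_{T^+}1_{\{|Z-a|\le\eps/2\}}\,g^+d\nu^+ .
\]
Moving $X$ and $Z$ by at most $\eps$ changes $XZ$ by $O(\ell\eps)$. So the integral over $T^-\times T^+$ equals
\[
\iint_{\R^2}e^{-ib\kappa aa'}k^-(a)k^+(a')\,da\,da'+O(|b|\ell\eps N^{-2}).
\]
Clearly $|k^\pm|_1\le1/N$. By~\eqref{eq-affine}, $\pi$ maps the product set $\{|X-a|\le\eps/2\}\times\{|Z-a'|\le\eps/2\}$ into a disc of radius $C\eps$. Hence $|k^-|_\infty|k^+|_\infty\le C$ by~\eqref{eq-density}, and so $|k^-|_2|k^+|_2\le C/N$. By Plancherel's theorem, the double integral is $O(|b|^{-1/2}N^{-1})$.

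Summing over the $N^2$ cells and adding~\eqref{eq-bad}, we obtain the bound
\[
C\big(N|b|^{-1/2}+|b|\ell^{5/2}+\ell^{1/2}+(N\ell)^{-1}\big)\le C|b|^{-1/24}. \qedhere
\]
\end{proof}

\section{Twisted transfer operators}
\label{sec-twisted}

Proposition~\ref{prop-bilinear} concerns the product measure $\nu^-\times\nu^+$. The next lemma finds times at which the past and the future are exactly independent.

\begin{lemma}
\label{lem-regen}
There exists $\delta\in(0,1)$ with the following property. For each $n\ge1$ there are numbers $0\le\lambda_\ba\le\nu[\ba]$, indexed by words with $n<|\ba|\le2n$, such that for all bounded measurable $g$,
\[
\Big|\int g\,d\nu^+-\sum_\ba\lambda_\ba\int g(\ba\xi)\,d\nu^+(\xi)\Big|\le(1-\delta)^n|g|_\infty .
\]
\end{lemma}

\begin{proof}
Let $C_1=(C_0+1)/(1-\theta)$ and $\delta=e^{-C_1}/C_1$. We construct functions $0<r_\ba\le p_\ba$ with $|\log r_\ba|_\theta\le C_1$, starting from $r_\ba=p_\ba$ for $|\ba|=n$. Given $r_\ba$ and $a\in\mathcal A$, put
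\[
r'(\xi)=p_a(\xi)r_\ba(a\xi),\qquad \lambda_{\ba a}=\delta\int r'\,d\nu^+,\qquad r_{\ba a}=r'-\lambda_{\ba a}.
\]
Then $r'\le p_{\ba a}$, so $\lambda_{\ba a}\le\nu[\ba a]$. Also $|\log r'|_\theta\le C_0+\theta C_1=C_1-1$, so $\lambda_{\ba a}\le C_1^{-1}\inf r'$. Hence $r_{\ba a}>0$ and $|\log r_{\ba a}|_\theta\le(C_1-1)/(1-C_1^{-1})=C_1$.

Now start from $\int g\,d\nu^+=\sum_{|\ba|=n}\int r_\ba(\xi)g(\ba\xi)\,d\nu^+$, and apply $n$ times the identity
\[
\int r_\ba(\xi)g(\ba\xi)\,d\nu^+=\sum_a\int\big(\lambda_{\ba a}+r_{\ba a}(\xi)\big)g(\ba a\xi)\,d\nu^+ .
\]
At each step the remaining mass $\sum_\ba\int r_\ba\,d\nu^+$ is multiplied by $1-\delta$.
\end{proof}

For $0\le\Re s\le1$, let $L_sg=L(e^{-s\psi}g)$. These operators on $\cB$ depend continuously on $s$. Put $\|g\|_{(s)}=|g|_\infty+|g|_\theta/(1+|s|)$. From~\eqref{eq-psi} and the bounds on $p_\ba$,
\[
\|L_s^ng\|_{(s)}\le C|g|_\infty+C\theta^n\|g\|_{(s)} .
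\]
The operator $L$ has a spectral gap on $\cB$ (see for example~\cite{AD}). Hence $|L_s^ng|\le CL^n|g|\le C|g|_1+C\theta_0^n\|g\|$ for some $\theta_0\in[\theta,1)$. Together these give
\begin{equation}
\label{eq-LY}
\|L_s^n\|_{(s)}\le C,\qquad \|L_s^{2n}g\|_{(s)}\le C|g|_1+C(1+|s|)\theta_0^n\|g\|_{(s)} .
\end{equation}

\begin{prop}
\label{prop-dolg}
The spectral radius of $L_s$ is less than $1$ for $0\le\Re s\le1$, $s\ne0$. For each $b_0>0$ there exist $C,c>0$ such that
\[
\|L_{ib}^n\|\le C(1+|b|)^2e^{-cn}\quad\text{for all $|b|\ge b_0$ and $n\ge0$.}
\]
\end{prop}

\begin{proof}
First let $|b|$ be large. Let $\|g\|_{(ib)}\le1$ and $|g'|_\infty\le1$. Apply Lemma~\ref{lem-regen} to
\[
\int L_{ib}^{2n}g\;g'\,d\nu^+=\int e^{-ib\psi_{2n}}g\;g'\circ\sigma^{2n}\,d\nu^+ .
\]
Fix $j\in(n,2n]$. For $|\ba|=j$ we have $g(\ba\xi)=g(\ba\xi^*)+O(|b|\theta^n)$. By~\eqref{eq-Delta}, the words of length $j$ contribute $O(|b|\theta^n)$ plus the integral in Proposition~\ref{prop-bilinear}, with
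\[
g^-(\omega)=\frac{\lambda_\ba}{\nu[\ba]}\,e^{-ib\psi_j(\ba\xi^*)}g(\ba\xi^*),
\qquad g^+=e^{-ib\psi_{2n-j}}\,g'\circ\sigma^{2n-j},
\]
where $\ba=\omega_{-j}\cdots\omega_{-1}$. Therefore
\[
|L_{ib}^{2n}g|_1\le Cn\big(|b|^{-1/24}+|b|\theta^n\big)+(1-\delta)^n .
\]
Take $n=n_b=\lceil C_2\log|b|\rceil$ with $C_2$ large. Applying~\eqref{eq-LY} to $L_{ib}^{2n}g$, we find that $\|L_{ib}^{4n_b}\|_{(ib)}\le|b|^{-1/25}$ for large $|b|$. Iteration gives $\|L_{ib}^n\|_{(ib)}\le C|b|^{1/25}e^{-cn}$ for all $n$, with $c$ independent of $b$. This proves the estimate for large $|b|$.

The unit ball of $\cB$ is relatively compact in $L^1$. By~\eqref{eq-LY} and Hennion's theorem~\cite{Hennion}, $L_s$ has spectral radius at most $1$ and essential spectral radius less than $1$. Suppose that $L_sg=\lambda g$ with $|\lambda|=1$ and $g\ne0$. If $\Re s>0$, then $|g|_1\le\int e^{-\psi_n\Re s}|g|\,d\nu^+\to0$, which is impossible. If $s=ib\ne0$, then $|g|\le L^n|g|\to|g|_1$, so $|g|$ is constant. Equality in the triangle inequality then forces $e^{-ib\psi}g=\lambda\,g\circ\sigma$. Hence $L_{ijb}\,g^j=\lambda^jg^j$ for all $j\ge1$, contradicting the estimate at large frequencies.

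This proves the first assertion. By compactness, it implies the estimate for the remaining bounded range of $b$.
\end{proof}

\section{Proof of Theorems~\ref{thm-exp} and~\ref{thm-poly}}
\label{sec-proofs}

We realise the suspension as
\[
\Omega=\{(x,u):u\in\Omega_x\},\qquad \Omega_x=[\chi(x),\chi(x)+H(x)),
\]
with projection $\Pi(x,u)=\phi_{u-\chi(x)}\pi x$. We keep the notation $\phi_t$ for the flow on $\Omega$, and $m$ for the measure $\nu\times du/\bar H$, where $\bar H=\int H\,d\nu$. Functions on $\Omega$ are extended by zero to $\Sigma\times\R$. With $\psi_{-n}=-\psi_n\circ\sigma^{-n}$, we have
\begin{equation}
\label{eq-flow}
V\circ\phi_t(x,u)=\sum_{n\in\Z}V(\sigma^nx,u+t-\psi_n(x)),\qquad (x,u)\in\Omega .
\end{equation}
Only one term can be nonzero. Its index $n_t(x,u)$ is the signed number of returns to the base up to time $t$.

Let $\tau(x)=1+2|\chi|_\infty+\sup\{H(y):y_0=x_0\}$. Then $\tau$ depends only on $x_0$, and $\tau\le H+C$. Moreover $|\psi|\le\tau$, and $|u|\le\tau(x)$ on $\Omega$. We write $\tau_n$ for the Birkhoff sums of $\tau$.

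\subsection{Approximation of observables}

\begin{lemma}
\label{lem-approx}
Let $v\in\cH^\eta$ with $|v|_\infty=1$, and let $l\ge1$. There is a function $v^{(l)}$ on $\Sigma\times\R$ that vanishes outside $\Omega$, depends only on $u$ and $x_{-l},\dots,x_l$, is smooth in $u$, and satisfies
\[
|v^{(l)}|\le1,\qquad \max_{1\le i\le5}|\partial_u^iv^{(l)}|\le C^l,\qquad |v^{(l)}-v\circ\Pi|_1\le C\|v\|_\eta\,e^{-cl}.
\]
\end{lemma}

\begin{proof}
For bounded $l$ take $v^{(l)}=0$. Otherwise let $\eps=\theta^{l/8}$. Mollify $v$ at scale $\eps$ and cut off near $\partial Q$. This gives a function $g$ with $|g|\le1$, ${\rm Lip}\,g\le C/\eps$ and $|g-v|_1\le C\|v\|_\eta\eps^\eta$, which vanishes where ${\rm dist}(q,\partial Q)\le2\eps$.

Suppose that $x_j=y_j$ for $|j|\le l$, that $\tau(x)\le\eps^{-4}$, and that $|u-u'|\le\eps^8$. We claim that
\begin{equation}
\label{eq-osc}
|g\circ\Pi(x,u)-g\circ\Pi(y,u')|\le C\eps^2 .
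\end{equation}
By symmetry we may suppose that the first term is nonzero. Then $\Pi(x,u)$ is at distance more than $2\eps$ from $\partial Q$, so $[u-2\eps,u+2\eps]\subset\Omega_x$. The endpoints of $\Omega_x$ and $\Omega_y$ differ by $O(\eps^8)$, so $[u'-\eps,u'+\eps]\subset\Omega_y$. By Lemma~\ref{lem-reg}, the positions of $\Pi(x,u+a)$ and $\Pi(y,u'+a)$ differ by $O(\eps^4)$ for $|a|\le\eps$. Hence neither particle has a collision during this time, and their velocities differ by $O(\eps^3)$. This proves~\eqref{eq-osc}.

Choose a point $y$ in each cylinder $[x_{-l},\dots,x_l]$ on which $\tau\le\eps^{-4}$. On this cylinder, let $v^{(l)}(x,\cdot)$ be the mollification of $g\circ\Pi(y,\cdot)$ at scale $\eps^8$. By the previous paragraph, it is supported in $\Omega_x$ and lies within $C\eps^2$ of $g\circ\Pi(x,\cdot)$. On the remaining cylinders put $v^{(l)}=0$. Their $m$-measure is at most $C\int_{\{\tau>\eps^{-4}\}}\tau\,d\nu=O(\eps^{4\beta})$.
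\end{proof}

Let $v_i$, $t_i$ and $i_0$ be as in~\eqref{eq-multi}, and put $\cN=\sum_i\|v_i\|_\eta\ge N$. Let $\Phi$ and $\Psi$ be the lifts to $\Omega$ of
\[
\prod_{i\le i_0}v_i\circ\phi_{t_i-t_{i_0}}\qquad\text{and}\qquad\prod_{i>i_0}v_i\circ\phi_{t_i-t_{i_0+1}},
\]
with their means subtracted. We must estimate $\int\Phi\,\Psi\circ\phi_t\,dm$ for $t=t_{i_0+1}-t_{i_0}$. By homogeneity, the case $N=2$ covers $\rho_{v,w}(t)$.

\begin{lemma}
\label{lem-pair}
For each $k\ge1$ there are mean zero functions $V,W$ on $\Omega$, bounded by $3$, with the following properties.
\begin{itemize}
\item[(i)] As functions on $\Sigma\times\R$, $V$ depends only on $u$ and $(x_j)_{j\le k}$, and $W$ depends only on $u$ and $(x_j)_{j\ge-k}$.
\item[(ii)] $W$ is smooth in $u\in\R$, and $|\partial_u^5W|\le C^k$.
\item[(iii)] $|V-\Phi|_1+|W-\Psi|_1\le C\cN e^{-ck}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $l=\lceil\delta k\rceil$, where $\delta>0$ is small. If $l$ is bounded or $N>e^l$, take $V=W=0$. Otherwise, replace each $v_i$ by $v_i^{(l)}$ in the two products, evaluate the factors by~\eqref{eq-flow}, and multiply both products by $1^{(l)}$. The $L^1$ error is at most $C\cN e^{-cl}$.

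The second product involves only terms with $n\ge0$ in~\eqref{eq-flow}, so it depends only on $u$ and $(x_j)_{j\ge-l}$. Its fifth derivative in $u$ is at most $N^5C^l\le(e^5C)^l$.

The first product involves only terms with $n\le0$. It depends on $(x_j)_{j>k}$ only through $\psi_n(x)$, and changing these symbols moves $\psi_n(x)$ by at most $C\theta^k$, uniformly in $n\le0$. Replace all of them by a fixed symbol. The error is at most $NC^l\theta^k$, which is $O(\cN\theta^{k/2})$ for small $\delta$. The factor $1^{(l)}$ keeps the support inside $\Omega$.

Finally, subtract multiples of $1^{(l)}$ to make the means zero. Since $\int1^{(l)}dm\ge\frac12$, the resulting functions are bounded by $3$.
\end{proof}

\subsection{Trajectories with many returns}

Let $K\ge2$ be an integer to be chosen, and put $j=Kk$. For $t\ge0$ define
\[
S(t)=\bar H\int_{\{n_t\ge j+k\}}V\,W\circ\phi_t\,dm
=\sum_{n\ge j+k}\iint V(x,u)\,W(\sigma^nx,u+t-\psi_n(x))\,du\,d\nu .
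\]
This function is bounded and continuous, and the last expression vanishes for $t\le0$. By Lemma~\ref{lem-pair}(iii),
\begin{equation}
\label{eq-split}
\int\Phi\,\Psi\circ\phi_t\,dm=\int_{\{n_t<j+k\}}\Phi\,\Psi\circ\phi_t\,dm+\bar H^{-1}S(t)+O(\cN e^{-ck}).
\end{equation}

We compute the Laplace transform $\widetilde S$ of $S$. For $n>k$ define
\begin{align*}
V_{n,s}(\xi)&=\int\Lambda(\omega,\xi)\int e^{s(u-\psi_n(x))}V(x,u)\,du\,d\nu^-(\omega),
\qquad x=\sigma^{-n}(\omega,\xi),\\
W_s(\xi)&=\int e^{-s(u+\psi_k(\xi))}W(\sigma^k(\omega,\xi),u)\,du .
\end{align*}
By Lemma~\ref{lem-pair}(i), $V(x,u)$ is independent of $\xi$ in the first line, and the second line is independent of $\omega$. The integral against $\Lambda\,d\nu^-$ is conditional expectation given the future, so $V_{n+1,s}=L_sV_{n,s}$. By Fubini's theorem, the term of $S$ with index $n+k$ has Laplace transform $\int V_{n,s}W_s\,d\nu^+$. Hence for $0<\Re s\le1$,
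\begin{equation}
\label{eq-Laplace}
\widetilde S(s)=\int(I-L_s)^{-1}V_{j,s}\cdot W_s\,d\nu^+,\qquad V_{j,s}=L_s^{j-k-1}V_{k+1,s}.
\end{equation}
By Proposition~\ref{prop-dolg}, this extends continuously to $s=ib\ne0$.

By~\eqref{eq-product} and~\eqref{eq-psi}, $\|V_{k+1,ib}\|\le C(1+|b|)$. Integration by parts gives $|W_{ib}|_1\le C^k(1+|b|)^{-5}$. Given $b_0>0$, Proposition~\ref{prop-dolg} therefore shows that for all sufficiently large $K$,
\begin{equation}
\label{eq-high}
\int_{|b|\ge b_0}|\widetilde S(ib)|\,db\le C^ke^{-c(j-k)}\le e^{-k}.
\end{equation}

Next consider $s$ near $0$. Let $Pg=\int g\,d\nu^+$. By the spectral gap, $G(s)=(I-L_s+P)^{-1}$ exists, and $G(0)1=1$, $PG(0)=P$. Put
\[
A(s)=PG(s)V_{j,s},\qquad B(s)=\int G(s)1\cdot W_s\,d\nu^+,\qquad D(s)=PG(s)L\Big(\int_0^\psi e^{-su}du\Big).
\]
Then $1-PG(s)1=PG(s)(1-L_s1)=sD(s)$. The formula for the inverse of a rank one perturbation gives
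\begin{equation}
\label{eq-low}
\widetilde S(s)=\int G(s)V_{j,s}\cdot W_s\,d\nu^++\frac{A(s)B(s)}{sD(s)} .
\end{equation}
Here $D$ is continuous and $D(0)=\bar H>0$. Since $V$ and $W$ have mean zero, $A(0)=B(0)=0$.

Since $\tau\in L^{1+\delta}$ for some $\delta\in(0,1)$, we have $A(s)=O(|s|^\delta)$ for fixed $k$ and $\Re s\ge0$. By dominated convergence, $\widetilde S(a+ib)\to\widetilde S(ib)$ in $L^1_{\rm loc}(db)$ as $a\downarrow0$. So the distributional Fourier transform of $S$ is the integrable function $\widetilde S(ib)$, and
\begin{equation}
\label{eq-inv}
S(t)=\frac1{2\pi}\int_\R e^{ibt}\,\widetilde S(ib)\,db .
\end{equation}

\subsection{Exponential tails}

\begin{proof}[Proof of Theorem~\ref{thm-exp}]
Here $\tau$ has exponential tails. By~\eqref{eq-product}, $\int e^{4b_0\tau_n}\,d\nu\le C^n$ if $b_0$ is small. Hence, for small $b_0$, all the ingredients of~\eqref{eq-low} are analytic near the disc $|s|\le b_0$, with $D\ne0$ there. On this disc, $\|V_{n,s}\|\le C^n$ and $|W_s|_1\le C^k$. Since $A(0)=0$, the function $\widetilde S$ is analytic on the disc, and $|\widetilde S(s)|\le C^j$ for $|s|=b_0$.

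In~\eqref{eq-inv}, replace the segment $[-ib_0,ib_0]$ by the left half of the circle $|s|=b_0$. The operators $L_{\pm ib_0}$ have spectral radius less than $1$. So there is $a\in(0,b_0)$ such that $\|L_s^n\|\le Ce^{-cn}$ on the part of this semicircle where $\Re s\ge-a$. On that part, \eqref{eq-Laplace} gives $|\widetilde S(s)|\le C^ke^{-c(j-k)}$. Fix $K$ so large that this is at most $e^{-k}$ and~\eqref{eq-high} holds. On the rest of the semicircle, $|e^{st}|\le e^{-at}$. Hence
\[
|S(t)|\le Ce^{-k}+C^je^{-at}.
\]
Also
\[
m(n_t<j+k)\le C\int\tau\,1_{\{\tau_{j+k}>t\}}\,d\nu\le C^je^{-b_0t}.
\]
By~\eqref{eq-split}, $|\int\Phi\,\Psi\circ\phi_t\,dm|\le C\cN e^{-ck}+C^{Kk}e^{-at}$. Now take $k=\lfloor\eps t\rfloor+1$ with $\eps$ small.
\end{proof}

\subsection{Polynomial tails}

For a function $g$ from $\R$ to a Banach space, let
\[
[g]=\sup_t(1+|t|)^{\beta+1}\|g(t)\|,\qquad \cF g(b)=\int e^{-ibt}g(t)\,dt .
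\]
We say that a function of $b$ has {\em size at most $C$} on an interval if it agrees there with some $\cF g$ such that $[g]\le C$. Since $[g*g']\le C[g][g']$, sizes are submultiplicative up to a constant. Fix a Schwartz function $\zeta$ such that $\cF\zeta$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$.

\begin{lemma}
\label{lem-Wiener}
Let $g$ take values in a unital Banach algebra. Suppose that $[g]<\infty$ and that $\cF g(0)$ is invertible. Then $(\cF g)^{-1}$ has finite size on some neighbourhood of $0$.
\end{lemma}

\begin{proof}
We may suppose that $\cF g(0)=I$. Put $\zeta_\delta(t)=\delta\zeta(\delta t)$ and $g_\delta=\zeta_\delta I-\zeta_\delta*g$. Then $|g_\delta|_1\le\int\|g(u)\|\,|\zeta-\zeta(\cdot-\delta u)|_1\,du\le\frac12$ for small $\delta$. If $t=t_1+\dots+t_n$, then some $|t_i|\ge|t|/n$, so $[g_\delta^{*n}]\le n^{\beta+2}2^{1-n}[g_\delta]$. Hence the series $\zeta_\delta I+\sum_{n\ge1}g_\delta^{*n}$ converges in the norm $[\,\cdot\,]$. Its transform equals $(\cF g)^{-1}$ on $[-\delta,\delta]$.
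\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-poly}]
We take $N=2$ and $|v|_\infty=|w|_\infty=1$, so that $\Phi$ and $\Psi$ are the lifts of $v$ and $w$. Let $t\ge2$.

{\em Step 1: sizes.}
For $|b|\le1$, the functions $L_{ib}$, $L(\int_0^\psi e^{-ibu}du)$, $V_{j,ib}$ and $W_{ib}$ are the Fourier transforms of the following functions of $z\in\R$:
\begin{gather*}
L\big(\zeta(z-\psi)\,\cdot\,\big),\qquad L\Big(\int_0^\psi\zeta(z-u)\,du\Big),\\
\int\Lambda\int\zeta(z+u-\psi_j(x))V(x,u)\,du\,d\nu^-,\qquad
\int\zeta(z-u-\psi_k)W(\sigma^k\cdot,u)\,du .
\end{gather*}
They take values in the bounded operators on $\cB$, in $\cB$, in $\cB$, and in $L^1(\nu^+)$ respectively.

Consider the third. For fixed $\omega$, the integrand is bounded in $\cB$, by~\eqref{eq-product} and~\eqref{eq-psi}. If $\tau_j(x)\le|z|/4$, then the argument of $\zeta$ has modulus at least $|z|/2$, so the norm is $O((1+|z|)^{-\beta-1})$. Moreover,
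\[
\nu(\tau_j>|z|/4)\le j\,\nu(\tau>|z|/4j)\le Cj^{\beta+2}(1+|z|)^{-\beta-1}.
\]
Thus $V_{j,ib}$ has size $O(j^{\beta+2})$. The same argument with $\tau_{k+1}$ in place of $\tau_j$ gives this bound for $W_{ib}$. With $\tau$ in place of $\tau_j$, and using $\|p_a\|\le C\nu[a]$, it shows that the first two functions have finite size.

By Lemma~\ref{lem-Wiener}, there is $b_0\in(0,\frac12)$, independent of $k$ and $K$, such that $G(ib)$ and $1/D(ib)$ have finite size on $[-2b_0,2b_0]$. Fix $K$ so that~\eqref{eq-high} holds. By~\eqref{eq-low},
\[
\cF\zeta(b/b_0)\,\widetilde S(ib)=\cF g_0(b)+\frac{\cF g_1(b)\,\cF g_2(b)}{ib}
\]
for scalar functions $g_i$ with $[g_0]+[g_1][g_2]\le Ck^{2\beta+4}$. Here $\cF g_1=A$ on $[-2b_0,2b_0]$, and $\cF g_2=\cF\zeta(\cdot/b_0)B/D$. In particular $\int g_1=\int g_2=0$.

{\em Step 2: many returns.}
Let $g_3(z)=\int_{-\infty}^zg_1=-\int_z^\infty g_1$, so that $|g_3(z)|\le C[g_1](1+|z|)^{-\beta}$. The inverse transform of $\cF g_1\,\cF g_2/(ib)$ is $g_3*g_2$, because both have derivative $g_1*g_2$ and vanish at infinity. Since $\int g_2=0$,
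\[
g_3*g_2(t)=\int\big(g_3(t-u)-g_3(t)\big)g_2(u)\,du .
\]
For $|u|\le t/2$, the difference in the integrand is at most $C[g_1]|u|t^{-\beta-1}$. For $t/2<|u|\le2t$, we use $|g_2(u)|\le C[g_2]t^{-\beta-1}$. The range $|u|>2t$ contributes $O([g_1][g_2]t^{-2\beta})$. Together with~\eqref{eq-high} and~\eqref{eq-inv}, this gives
\[
|S(t)|\le Ce^{-k}+Ck^{2\beta+4}\,t^{-\beta-1}\int_0^t(1+u)^{-\beta}\,du .
\]

{\em Step 3: few returns.}
Let $n\ge1$. For given $x$, the set of $u$ with $n_t(x,u)=n$ has length at most $\min\{\tau(x),\tau(\sigma^nx)\}$. It is empty unless $\tau(\sigma^ix)>t/(n+1)$ for some $0\le i\le n$. At least one of the indices $0,n$ differs from $i$. By~\eqref{eq-product}, the joint law of two distinct coordinates is at most a constant times the product law. Hence
\begin{equation}
\label{eq-few}
m(n_t=n)\le C(n+1)\,\nu\big(\tau>t/(n+1)\big)\int\tau\,d\nu\le Cn^{\beta+2}t^{-\beta-1}.
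\end{equation}
Take $k=\lceil C_3\log t\rceil$ with $C_3$ large. By~\eqref{eq-split}, \eqref{eq-few} and Step~2,
\[
\rho_{v,w}(t)=\int_{\{n_t=0\}}\Phi\,\Psi\circ\phi_t\,dm+O(\cN t^{-\beta'}).
\]
Also $m(n_t=0)\le C\int_{\{H>t\}}H\,d\nu=O(t^{-\beta})$.

It remains to compare $\{n_t=0\}$ with $\Pi^{-1}E_t$. The set $\{n_t=0\}\setminus\Pi^{-1}E_t$ lies over $\{R>K_0\log t\}$. By H\"older's inequality and the exponential tails of $R$, its measure is $O(t^{-\beta-1})$ for large $K_0$. The set $\Pi^{-1}E_t\setminus\{n_t=0\}$ is contained in $\{1\le n_t\le K_0\log t\}$, which has measure $O(t^{-\beta'})$ by~\eqref{eq-few}.
\end{proof}

\section{Billiard flows}
\label{sec-bill}

For each example below, the cited papers obtain a Young tower with exponential tails for $\hf$ by verifying the conditions of Chernov~\cite{Chernov99}; see also~\cite{CZ05}. Those conditions include uniform transversality and bounded curvature of unstable manifolds. Bounded curvature of stable manifolds follows by time reversal. (On a circular arc, reversal exchanges the first and last collisions of a run. The run acts as a linear shear, which does not increase the curvature of unstable curves.) Taking $U$ to be the smallest solid rectangle containing the base of the tower, we have (Y1)--(Y4). Condition (J) is supplied by the next lemma.

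\begin{lemma}
\label{lem-J}
Suppose that for each $y\in\hM$, the collisions strictly between $y$ and $\hf y$ satisfy one of the following.
\begin{itemize}
\item[(i)] None of them is focusing.
\item[(ii)] They form a run on a circular arc containing $y$, possibly followed by collisions with straight sides.
\end{itemize}
Then {\rm(J)} holds.
\end{lemma}

\begin{proof}
We use the standard description of Jacobi fields~\cite[Chapter~3]{CM}. With a suitable choice of signs, $J$ is continuous, and it is affine between collisions. At a collision, $|J|=\cos\varphi\,|dr|$, and the one-sided derivatives of $J$ are $O(|dr|+|d\varphi|)$. The derivative jumps by $2\mathcal KJ/\cos\varphi$, where the boundary curvature $\mathcal K$ is positive on dispersing arcs.

In case (i), $|J|$ is convex, so it is bounded by its values at the two ends.

In case (ii), $J$ is affine from the last collision of the run until the time $\hh(y)$. Its slope and its final value are $O(|D\hf\dot y|)$, which gives (J) on this interval. During the run, $\varphi$ is constant and $dr$ is an affine function of the number of collisions. So $|J|$ is bounded there by its values at the first and last collisions of the run.
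\end{proof}

\subsection{Bunimovich flowers}

We consider the flowers treated in~\cite{CZ05,BM}. The boundary consists of dispersing arcs and of circular focusing arcs, meeting transversally. Each focusing arc is shorter than a semicircle, and its full circle lies in $Q$.

\begin{thm}
\label{thm-flowers}
The flow in such a Bunimovich flower is exponentially mixing of all orders on $\cH^\eta$, in the sense of Theorem~\ref{thm-exp}. Its time-one map satisfies the vector-valued ASIP of Corollary~\ref{cor-ASIP}.
\end{thm}

\begin{proof}
Let $\hM$ consist of the dispersing collisions and the first collision of each run on a focusing arc. Chernov \& Zhang~\cite{CZ05} provide the tower for $\hf$, and Lemma~\ref{lem-J} gives (J). A run traces a polygonal line inscribed in its arc, so it is shorter than that arc. Hence $\hh$ is bounded, and Theorem~\ref{thm-exp} applies.
\end{proof}

\subsection{Dispersing billiards with cusps}

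We consider the tables of~\cite{CM07,BM}, bounded by dispersing arcs that meet at zero angle.

\begin{thm}
\label{thm-cusps}
Let $\phi_t$ be the flow in a dispersing billiard with cusps, and let $\eta\in(0,1]$. There exist $C,c>0$ such that
\[
|\rho_{v,w}(t)|\le C\|v\|_\eta\|w\|_\eta\,e^{-ct}
\]
for all $t\ge0$ and all $v,w\in\cH^\eta$, in particular for all $\eta$-H\"older functions on $Q\times S^1$. Moreover~\eqref{eq-multi} holds, and the time-one map satisfies the vector-valued ASIP of Corollary~\ref{cor-ASIP}.
\end{thm}

\begin{proof}
Let $\hM$ be the cross-section of Chernov \& Markarian~\cite{CM07}, which omits the collisions deep inside the cusps. They provide the tower for $\hf$, and Lemma~\ref{lem-J}(i) gives (J). The time spent in a cusp is bounded~\cite[p.~738]{CM07}, so $\hh$ is bounded, as noted in~\cite{BM}. Now apply Theorem~\ref{thm-exp} and Corollary~\ref{cor-ASIP}.
\end{proof}

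\begin{rmk}
The bound on the time spent in a cusp needs only convexity of the walls. If $q_0$ is the vertex, then $\langle q-q_0,\vel\rangle$ is bounded, increases at unit rate during free flight, and does not decrease at collisions inside the cusp. So the proof also applies to the cusps at flat points studied by Zhang~\cite{Zhang}, with the induced map constructed there. For those tables the known decay rates for the billiard map are arbitrarily small powers of $1/n$.
\end{rmk}

\subsection{Bunimovich stadia}

Let $\mathcal V\subset Q\times S^1$ be the set of bouncing ball states. These have position in the closed rectangle between the straight sides, and velocity perpendicular to those sides.

\begin{thm}
\label{thm-stadia}
For the stadium flow, $|\rho_{v,w}(t)|\le C\|v\|_\eta\|w\|_\eta\,t^{-1}$ for all $v,w\in\cH^\eta$. Suppose in addition that $v,w$ are H\"older and have mean zero.
\begin{itemize}
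\item[(a)] If both are positive on $\mathcal V$, then $\rho_{v,w}(t)\ge c/t$ for all large $t$ (for real-valued $v,w$).
\item[(b)] If one of them vanishes on $\mathcal V$, then $\rho_{v,w}(t)=O(t^{-1-\eps})$ for some $\eps>0$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\hM$ consist of the first collision of each run on a semicircle. By~\cite{Markarian,CZ05}, $\hf$ has a tower with exponential tails, and $\mu(\hh>t)=O(t^{-2})$. By~\cite{CZ08}, the total number of collisions in a return to $Y$ has tail $O(n^{-2})$. Since $h$ is bounded, $\nu(H>t)=O(t^{-2})$. Lemma~\ref{lem-J} gives (J). So Theorem~\ref{thm-poly} applies with $\beta=1$, and proves the upper bound.

Let $E_t'$ be the set of $z\in E_t$ whose trajectory visits $\hM$ within time $\sqrt t$ of time $0$ or of time $t$. Put $n=\lfloor K_0\log t\rfloor+1$. In the first case, $z=\phi_uy$ with $|u|\le\sqrt t$, where $y\in\hM$ is the last visit before time $0$ or the first visit after it. For large $t$, the next $n$ returns of $y$ take a total time greater than $t/2$. The second case is the same with time reversed. Hence
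\[
m(E_t')\le C\sqrt t\;n\,\mu(\hh>t/2n)=O\big(t^{-3/2}(\log t)^3\big).
\]

Let $z\in E_t\setminus E_t'$. A run on a semicircle takes bounded time, so the trajectory hits only straight sides within time $\sqrt t/2$ of times $0$ and $t$. Therefore $z$ and $\phi_tz$ are within $O(t^{-1/2})$ of $\mathcal V$. Since $m(E_t)=O(1/t)$, this proves (b).

For (a), the product $v\,w\circ\phi_t$ is bounded below on $E_t\setminus E_t'$ by a positive constant when $t$ is large. Also $m(E_t)\ge c/t$, because $E_t$ contains all states in the middle third of the rectangle whose velocity is within an angle $c/t$ of the perpendicular direction.
\end{proof}

\subsection{Lorentz gases with infinite horizon}

Let $Q\subset\T^2$ be the complement of finitely many convex scatterers with disjoint closures, $C^3$ boundaries and positive curvature. A corridor is a maximal strip of parallel closed geodesics that avoid the scatterers. We assume that there is a corridor of positive width. There are finitely many such corridors. Let $d_i$ be their widths and $l_i$ the lengths of their closed geodesics.

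\begin{thm}
\label{thm-Lorentz}
There exists $\eps>0$ such that for all mean zero $v,w\in\cH^\eta$,
\[
\rho_{v,w}(t)=\int_{\{\text{\rm no collision in }(0,t]\}}v\,w\circ\phi_t\,dm+O\big(\|v\|_\eta\|w\|_\eta\,t^{-1-\eps}\big).
\]
In particular, the velocity autocorrelation satisfies
\[
\lim_{t\to\infty}\;t\int\langle\vel,\vel\circ\phi_t\rangle\,dm=\frac1{\pi\,{\rm Area}(Q)}\sum_i l_i\,d_i^2 .
\]
\end{thm}

\begin{proof}
Take $\hM=M$, so that (J) holds by Lemma~\ref{lem-J}(i). The tower is due to Chernov~\cite{Chernov99}. Both $\mu(h>t)$ and $\nu(H>t)$ are $O(t^{-2})$; see~\cite[Section~9]{BBM}. So Theorem~\ref{thm-poly} applies with $\beta=1$. For the first assertion, it remains to show that
\begin{equation}
\label{eq-Lorentz}
m(1\le N_t\le K_0\log t)=O(t^{-1-\eps}).
\end{equation}

We use a result of Sz\'asz \& Varj\'u~\cite[Lemma~16]{SV}; see also~\cite[Lemma~5.1]{CZ08} and~\cite[Lemma~9.8]{BBM}. Let $M_l=\{\lfloor h\rfloor=l\}$. There is $\kappa\in(0,1)$ such that for every sufficiently large $K$,
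\[
\mu\big(y\in M_l: h(f^iy)>l^{1-\kappa}\text{ for some }1\le i\le K\log l\big)\le C_K\,l^{-\kappa}\mu(M_l).
\]
By time reversal, the same holds with $f^{-i}$ in place of $f^i$.

Let $1\le n\le K_0\log t$. Then
\[
m(N_t=n)\le C\int\min\{h,h\circ f^n\}\,1_{\{h+h\circ f+\dots+h\circ f^n>t\}}\,d\mu .
\]
Split the integral according to the index $i$ of the longest of these $n+1$ flights, and according to the value $l\ge t/(n+1)-1$ for which $f^iy\in M_l$. One of the indices $0,n$ differs from $i$, and $n\le2K_0\log l$ for large $t$. So the minimum is at most $l^{1-\kappa}$ outside a set of measure $Cl^{-\kappa}\mu(M_l)$, and it is always at most $l+1$. Hence
\[
m(N_t=n)\le Cn\sum_{l\ge t/(n+1)-1}l^{1-\kappa}\mu(M_l)\le Cn^{2+\kappa}t^{-1-\kappa}.
\]
Summing over $n$ proves~\eqref{eq-Lorentz}.

Now apply the first assertion to the two components of $\vel$. This shows that the velocity autocorrelation equals $m(N_t=0)+O(t^{-1-\eps})$. By~\cite[Theorem~1]{NSV}, $m(N_t=0)$ is asymptotic to the sum over the corridors of the probability of staying in that corridor up to time $t$. The $i$th corridor has area $l_id_i$. From each of its points, the directions that stay in it have angular measure asymptotic to $2d_i/t$. Dividing by the total volume $2\pi\,{\rm Area}(Q)$ gives the stated limit.
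\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} J.~Aaronson and M.~Denker. Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps. {\em Stoch. Dyn.} {\bf 1} (2001) 193--237.

\bibitem{BDL} V.~Baladi, M.~F. Demers and C.~Liverani. Exponential decay of correlations for finite horizon Sinai billiard flows. {\em Invent. Math.} {\bf 211} (2018) 39--177.

\bibitem{BBM} P.~B\'alint, O.~Butterley and I.~Melbourne. Polynomial decay of correlations for flows, including Lorentz gas examples. {\em Comm. Math. Phys.} {\bf 368} (2019) 55--111.

\bibitem{BM} P.~B\'alint and I.~Melbourne. Decay of correlations and invariance principles for dispersing billiards with cusps, and related planar billiard flows. {\em J. Stat. Phys.} {\bf 133} (2008) 435--447.

\bibitem{Chernov99} N.~Chernov. Decay of correlations and dispersing billiards. {\em J. Stat. Phys.} {\bf 94} (1999) 513--556.

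\bibitem{Chernov07} N.~Chernov. A stretched exponential bound on time correlations for billiard flows. {\em J. Stat. Phys.} {\bf 127} (2007) 21--50.

\bibitem{CM} N.~Chernov and R.~Markarian. {\em Chaotic Billiards.} Math. Surveys Monogr. {\bf 127}, Amer. Math. Soc., 2006.

\bibitem{CM07} N.~Chernov and R.~Markarian. Dispersing billiards with cusps: slow decay of correlations. {\em Comm. Math. Phys.} {\bf 270} (2007) 727--758.

\bibitem{CY} N.~Chernov and L.-S. Young. Decay of correlations for Lorentz gases and hard balls. In {\em Hard Ball Systems and the Lorentz Gas}, Springer, 2000, 89--120.

\bibitem{CZ05} N.~Chernov and H.-K. Zhang. Billiards with polynomial mixing rates. {\em Nonlinearity} {\bf 18} (2005) 1527--1553.

\bibitem{CZ08} N.~Chernov and H.-K. Zhang. Improved estimates for correlations in billiards. {\em Comm. Math. Phys.} {\bf 277} (2008) 305--321.

\bibitem{DL} M.~F. Demers and C.~Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.

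\bibitem{Dettmann} C.~P. Dettmann. New horizons in multidimensional diffusion: the Lorentz gas and the Riemann hypothesis. {\em J. Stat. Phys.} {\bf 146} (2012) 181--204.

\bibitem{Dolgopyat} D.~Dolgopyat. On decay of correlations in Anosov flows. {\em Ann. of Math.} {\bf 147} (1998) 357--390.

\bibitem{DJ} S.~Dyatlov and L.~Jin. Dolgopyat's method and the fractal uncertainty principle. {\em Anal. PDE} {\bf 11} (2018) 1457--1485.

\bibitem{FM} B.~Friedman and R.~F. Martin. Behavior of the velocity autocorrelation function for the periodic Lorentz gas. {\em Phys. D} {\bf 30} (1988) 219--227.

\bibitem{G04} S.~Gou\"ezel. Sharp polynomial estimates for the decay of correlations. {\em Israel J. Math.} {\bf 139} (2004) 29--65.

\bibitem{G10} S.~Gou\"ezel. Almost sure invariance principle for dynamical systems by spectral methods. {\em Ann. Probab.} {\bf 38} (2010) 1639--1671.

\bibitem{Hennion} H.~Hennion. Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. {\em Proc. Amer. Math. Soc.} {\bf 118} (1993) 627--634.

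\bibitem{KB} A.~Katok, with K.~Burns. Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems. {\em Ergodic Theory Dynam. Systems} {\bf 14} (1994) 757--785.

\bibitem{KKM} A.~Korepanov, Z.~Kosloff and I.~Melbourne. Explicit coupling argument for non-uniformly hyperbolic transformations. {\em Proc. Roy. Soc. Edinburgh Sect. A} {\bf 149} (2019) 101--130.

\bibitem{Liverani} C.~Liverani. On contact Anosov flows. {\em Ann. of Math.} {\bf 159} (2004) 1275--1312.

\bibitem{Markarian} R.~Markarian. Billiards with polynomial decay of correlations. {\em Ergodic Theory Dynam. Systems} {\bf 24} (2004) 177--197.

\bibitem{M07} I.~Melbourne. Rapid decay of correlations for nonuniformly hyperbolic flows. {\em Trans. Amer. Math. Soc.} {\bf 359} (2007) 2421--2441.

\bibitem{M18} I.~Melbourne. Superpolynomial and polynomial mixing for semiflows and flows. {\em Nonlinearity} {\bf 31} (2018) R268--R316.

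\bibitem{MT} I.~Melbourne and D.~Terhesiu. Operator renewal theory for continuous time dynamical systems with finite and infinite measure. {\em Monatsh. Math.} {\bf 182} (2017) 377--431.

\bibitem{NSV} P.~N\'andori, D.~Sz\'asz and T.~Varj\'u. Tail asymptotics of free path lengths for the periodic Lorentz process: on Dettmann's geometric conjectures. {\em Comm. Math. Phys.} {\bf 331} (2014) 111--137.

\bibitem{Pollicott} M.~Pollicott. On the rate of mixing of Axiom A flows. {\em Invent. Math.} {\bf 81} (1985) 413--426.

\bibitem{SV} D.~Sz\'asz and T.~Varj\'u. Limit laws and recurrence for the planar Lorentz process with infinite horizon. {\em J. Stat. Phys.} {\bf 129} (2007) 59--80.

\bibitem{Tsujii} M.~Tsujii. Quasi-compactness of transfer operators for contact Anosov flows. {\em Nonlinearity} {\bf 23} (2010) 1495--1545.

\bibitem{Young98} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. {\em Ann. of Math.} {\bf 147} (1998) 585--650.

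\bibitem{Zhang} H.-K. Zhang. Decay of correlations for billiards with flat points II: cusps effect. arXiv:1605.07714.

\end{thebibliography}

\end{document}
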